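\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\Xb}{\overline{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}

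\begin{document}

\title{Zeta functions of curves and isomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Zariski topology determines neither a surface over a finite field nor an arithmetic surface: the affine ones are all homeomorphic. We prove that a homeomorphism between two normal quasi-projective surfaces of either kind is induced by an isomorphism (of perfections, in positive characteristic) as soon as corresponding curves have the same zeta function. It follows that the Torelli theorem of Koll\'ar, Lieblich, Olsson and Sawin also holds for normal projective surfaces over finite fields.
\end{abstract}

\maketitle

\section{Introduction}

Two elementary invariants of a scheme of finite type over $\Z$ are its topological space and the function that assigns to a closed point $x$ its norm $Nx$, the order of its residue field. For an integral scheme of dimension one they amount to the zeta function, and Ga{\ss}mann's examples \cite{Gassmann} show that this does not determine the scheme. The known ways of recovering a global field use much more, for instance its absolute Galois group or all of its abelian $L$-series \cite{CdSLMS}.

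In higher dimension the topology alone can be enough. Koll\'ar \cite{Kollar} proved this for normal projective varieties of dimension at least four in characteristic zero, and in dimension three over finitely generated extensions of $\Q$. Castle and O'Gorman \cite{CO} proved it, up to normalisation and purely inseparable maps, for irreducible quasi-projective varieties of dimension at least two over uncountable algebraically closed fields.

Two-dimensional schemes of finite type over $\Z$ lie at the other extreme. Wiegand \cite{W78,W86} found that $\Spec \Z[x]$ and the affine surfaces over finite fields are homeomorphic to each other, and Wiegand and Krauter \cite{WK} gave projective examples. Recently Kim \cite{Kim} proved Wiegand's conjecture that all two-dimensional domains of finite type over $\Z$ have homeomorphic spectra.

This raises the problem of what has to be added to the topology of such a scheme in order to recover it. For varieties, Lieblich and Olsson \cite{LO} proposed adding the linear equivalence of divisors. The Torelli theorem of Koll\'ar, Lieblich, Olsson and Sawin \cite[Main Theorem, part A]{KLOS} says that this suffices for a proper normal geometrically integral variety of dimension at least two, provided that the ground field is infinite or that the variety is Cohen--Macaulay of dimension at least three. It leaves open the case of surfaces over finite fields.

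We show that it is enough to add the zeta functions of the curves, in every characteristic and without assuming properness. By a \emph{surface} we mean an integral normal scheme of Krull dimension two that is quasi-projective over $\Z$. A \emph{curve} on it is an irreducible closed subset $Z$ of dimension one, and $\zeta_Z(s)=\prod_x(1-Nx^{-s})^{-1}$, the product running over the closed points of $Z$. We write $X^\pf$ for the perfection of $X$ in positive characteristic, and put $X^\pf=X$ in characteristic zero.

\begin{theoremA}\label{thm:A}
Let $\varphi\colon X\to Y$ be a homeomorphism of surfaces such that $\zeta_{\varphi(Z)}=\zeta_Z$ for every curve $Z\subset X$. Then $\varphi$ is induced by an isomorphism $X^\pf\to Y^\pf$. This isomorphism is unique in characteristic zero, and unique up to a power of Frobenius in positive characteristic.
\end{theoremA}

For example, the only automorphisms of the ordered set $\Spec\Z[x]$ that preserve the indices of the maximal ideals are those given by $x\mapsto\pm x+a$.

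The first step of the proof is to see that $\varphi$ preserves norms and, on an open subset, a fibration over a one-dimensional base. In characteristic zero the fibration is given. Over a finite field it has to be found. On a proper normal variety, infinitely many pairwise disjoint prime divisors always come from a fibration \cite{BPS}, but on an open surface they need not. We use zeta functions to bound the degrees of the curves involved, and then obtain a fibration from the pigeonhole principle. The second step is the following theorem; fibred surfaces are introduced in Definition~\ref{def:fibred}.

\begin{theoremA}\label{thm:B}
Let $\varphi\colon X\to Y$ be a homeomorphism of fibred surfaces that preserves norms and maps every closed fibre onto a closed fibre. Then $\varphi$ is induced by an isomorphism $X^\pf\to Y^\pf$.
\end{theoremA}

Here one takes a pencil of divisors $D_t$ on the generic fibre of $X$. The classes of the divisors $\varphi(D_t)$ lie in a group of finite rank, and their reductions are governed by the reductions of $t$. By the Chinese remainder theorem the reductions of $t$ are independent of each other, while by the Chebotarev density theorem the reductions of such a group are not. This forces the class to be constant.

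Several of the tools are borrowed. Reconstruction through pencils is the strategy of \cite{BT} and \cite{KLOS}, and recovering multiplication before addition goes back to Uchida \cite{Uchida}. We combine Kummer theory with the density theorem as is done for the support problem \cite{CS}, and Lemma~\ref{lem:serre} is an argument of Serre \cite{Serre}. The degree bound uses the inequality of Mason and Stothers \cite{Mason,Stothers}.

Norms can be read off from the sizes of linear systems. Theorem~\ref{thm:A} therefore leads to the missing case of surfaces in the Torelli theorem.

\begin{cor}
Let $X$ and $Y$ be integral normal projective surfaces over finite fields, and let $\varphi\colon X\to Y$ be a homeomorphism. Suppose that a Weil divisor $D$ on $X$ is principal if and only if $\varphi(D)$ is principal. Then $\varphi$ is induced by a unique isomorphism of schemes $X\to Y$.
\end{cor}

Since normal proper surfaces over finite fields are projective \cite{Artin}, the corollary applies to all of them. We do not treat schemes of higher dimension in this paper, nor continuous maps that are not bijective.

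\section{Preliminaries}

This section fixes conventions and collects the facts about curves and fibrations that are needed later.

The letters $X$ and $Y$ denote surfaces, with function fields $K$ and $K'$. We write $p$ for the characteristic exponent of the field at hand, so $p=1$ in characteristic zero, and $K^\pf$ for the perfect closure of $K$. ``Almost all'' means all but finitely many. The local ring of a surface at a closed point has dimension two, so infinitely many curves pass through that point.

An \emph{inseparable modification} of $X$ is its normalisation in a finite purely inseparable extension of $K$. It is a surface with the same topological space, the same norms and the same perfection as $X$.

\subsection*{Curves over finite fields}
Let $Z$ be a curve of characteristic $p>1$ with function field $L$. Let $p^n$ be the order of the constant field of $L$, and let $g$ be the genus of the smooth projective model of $L$ over that field. Let $r$ be the number of geometric points of this model that do not lie over $Z$; we call them the points at infinity. The degree $\deg u$ of $u\in L$ is its number of geometric poles, counted with multiplicity. We regard $\zeta_Z$ as a rational function of $T=p^{-s}$, and write $\deg\zeta_Z$ for the degree of its numerator minus the degree of its denominator.

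\begin{lemma}\label{lem:curves}
With this notation the following hold.
\begin{enumerate}
\item The number $p^n$ is the largest power $q$ of $p$ such that $Nx$ is a power of $q$ for almost all closed points $x\in Z$.
\item We have $\deg\zeta_Z\geq n(2g-2+r)$, with equality if $Z$ is regular.
\item If $u\in L$ is not a $p$-th power, and $u$ and $u-1$ are units on $Z$, then $\deg u\leq 2g-2+r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Weil bound, $L$ has places of every sufficiently large degree over its constant field. This gives (1).

The zeta function of the projective model has degree $n(2g-2)$, and removing a closed point of norm $p^d$ raises the degree by $d$. So equality holds in (2) for the normalisation of $Z$. Passing from the normalisation to $Z$ replaces the points above each singular point by a single point whose norm is no larger than theirs. This cannot lower the degree.

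In (3) the map $u$ is separable, and its fibres over $0$, $1$ and $\infty$ together contain at most $r$ points. The Riemann--Hurwitz formula gives $2g-2\geq-2\deg u+(3\deg u-r)$.
\end{proof}

\subsection*{Fibrations}

\begin{definition}\label{def:fibred}
Let $B$ be a regular integral affine scheme of dimension one and of finite type over $\Z$. A surface $X$ is \emph{fibred} over $B$ if it is given as an open subscheme, meeting every fibre, of a smooth projective $B$-scheme $\Xb$ whose fibres are geometrically connected curves. The \emph{closed fibres} of $X$ are the curves $X_v=X\cap\Xb_v$, for closed points $v\in B$. The other curves on $X$ are called \emph{horizontal}.
\end{definition}

A dense open subset of a fibred surface is again fibred, once finitely many points are removed from $B$.

\begin{lemma}\label{lem:standard}
Let $F\subset K$ be a global field that is algebraically closed in $K$. After an inseparable modification, a dense open subset of $X$ is fibred over a base whose function field is purely inseparable over $F$.
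\end{lemma}

\begin{proof}
The field $F^\pf$ is algebraically closed in $KF^\pf$. Hence $KF^\pf$ is the function field of a smooth projective geometrically connected curve over $F^\pf$. For a large enough finite subextension $F_1$ of $F^\pf/F$, this curve descends to a smooth curve over $F_1$ with function field $KF_1$. Spread it out to some $\Xb\to B$. The normalisation of $X$ in $KF_1$ is birational to $\Xb$.
\end{proof}

Let $X$ be fibred over $B$, let $F$ be the function field of $B$, and put
\[
k=F^\pf,\qquad C=\Xb\times_B\Spec k.
\]
The field $k$ is infinite, and the perfect closure of $k(C)$ is $K^\pf$. We identify the horizontal curves on $X$ with a cofinite set $U$ of closed points of $C$. An effective divisor on $C$, or on $\Xb_v$, is called \emph{clean} if it is reduced and supported on $U$, or on $X_v$, respectively.

A closed point $v\in B$ extends uniquely to a place of $k$, with the same residue field. Any divisor or function on $C$ is defined over a finite purely inseparable extension of $F$, and the corresponding base change of $\Xb$ is smooth and has the same closed fibres. So the usual theory of good reduction applies. It provides a map $D\mapsto D_v$ from divisors on $C$ to divisors on $\Xb_v$ with the following properties.
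\begin{enumerate}
\item[(R1)] The map is additive, preserves degrees and effectivity, and is compatible with reduction on the Jacobian. For $P\in U$, a point of $X_v$ lies in the support of $P_v$ if and only if it lies on the horizontal curve $P$.
\item[(R2)] If $D$ is clean, then so is $D_v$ for almost all $v$. If $D$ is effective and $D_v$ is clean for one $v$, then $D$ is clean.
\item[(R3)] Let $h\in k(C)$ be non-constant, with fibres $D_t$ for $t\in\PP^1(k)$. For almost all $v$ there is a finite map $h_v\colon\Xb_v\to\PP^1$ such that, for every $t$, the divisor $(D_t)_v$ is the fibre of $h_v$ over the reduction of $t$.
\item[(R4)] Let $\dv g=D-E$ with $D$ and $E$ effective. After multiplication by an element of $k^\times$, the function $g$ has a reduction $\bar g$ with divisor $D_v-E_v$. If the reduction $\bar y$ of a geometric point $y$ at a place above $v$ lies outside $D_v$ and $E_v$, then $g(y)$ is a unit at that place, with residue $\bar g(\bar y)$.
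\end{enumerate}

\subsection*{Division points}
Let $E$ be the perfect closure of a global field $E_0$, and let $A$ be an abelian variety over $E_0$ or the group $\Gm$. In positive characteristic multiplication by $p$ factors through Frobenius, so in all cases
\[
A(E)\otimes\Z[1/p]=A(E_0)\otimes\Z[1/p].
\]
For an abelian variety this $\Z[1/p]$-module is finitely generated, by the Mordell--Weil--Lang--N\'eron theorem \cite[Ch.~6]{Lang}. For $\Gm$ it is free modulo torsion, and by the unit theorem the elements that are units outside a given finite set of places span a finitely generated submodule.

\begin{lemma}\label{lem:serre}
Let $\ell\neq p$ be a prime and put $E_n=E(A[\ell^n])$. If $a\in A(E)$ lies in $\ell^nA(E_n)$ for every $n$, then $a$ has finite order.
\end{lemma}

\begin{proof}
The compatible systems of $\ell$-power division points of $a$ form a torsor under the Tate module of $A$. It extends to an affine space under the rational Tate module $V$. The absolute Galois group of $E$ acts on this space through a compact $\ell$-adic Lie group $G$ of affine maps. By assumption, $G$ contains no translation other than the identity.

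Let $\gamma\in G$ be a Frobenius element at a place of good reduction not dividing $\ell$. By Weil's theorem (or directly, for $\Gm$), its eigenvalues on $V$ are algebraic numbers whose complex absolute values all equal one number $\rho>1$. Hence $\gamma$ has a fixed point, which we take as the origin. The Lie algebra of the affine group is then $\mathfrak{gl}(V)\oplus V$. Both summands are stable under $\operatorname{Ad}\gamma$, whose eigenvalues have absolute value $1$ on the first and $\rho$ on the second. So $\Lie G$ is the sum of its intersections with the two summands. Its intersection with $V$ is zero, and therefore an open subgroup of $G$ fixes the origin.

It follows that a non-zero multiple of $a$ is infinitely $\ell$-divisible in $A(\tilde E)$, for a finite extension $\tilde E$ of $E$. As $A(\tilde E)\otimes\Z[1/p]$ is free modulo torsion, $a$ has finite order.
\end{proof}

\section{Main theorem}

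We compare four ways of identifying two surfaces.

\begin{definition}
Let $X$ and $Y$ be surfaces.
\begin{itemize}
\item $\Iso(X,Y)$ is the set of isomorphisms $X^\pf\to Y^\pf$, taken modulo powers of Frobenius in positive characteristic.
\item $\Iso_\zeta(X,Y)$ is the set of homeomorphisms $\varphi\colon X\to Y$ with $\zeta_{\varphi(Z)}=\zeta_Z$ for every curve $Z\subset X$.
\item $\Iso_N(X,Y)$ is the set of homeomorphisms $\varphi\colon X\to Y$ with $N\varphi(x)=Nx$ for every closed point $x\in X$.
\item $\Iso_N^\circ(X,Y)$ is the set of homeomorphisms $\varphi\colon X\to Y$ with $N\varphi(x)=Nx$ for every closed point $x$ of some dense open subset of $X$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main}
There are maps
\[
\begin{tikzcd}
\Iso(X,Y) \arrow[r,"\Theta_1"] & \Iso_\zeta(X,Y) \arrow[d,"\Theta_2"] \\
\Iso_N^\circ(X,Y) \arrow[u,"\Theta_4"] & \Iso_N(X,Y) \arrow[l,"\Theta_3"]
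\end{tikzcd}
\]
that leave the underlying homeomorphism unchanged, and all four are bijections.
\end{theorem}

Theorem~\ref{thm:A} is the statement that $\Theta_1$ is bijective. In Section~\ref{sec:fields} we show that an element of $\Iso(X,Y)$ is determined by its homeomorphism, so that only the existence of the four maps has to be proved. The first three are dealt with in Section~\ref{sec:easy}. Section~\ref{sec:fibred} contains the proof of Theorem~\ref{thm:B}. In Section~\ref{sec:theta4} we construct the fibrations, obtain $\Theta_4$, and deduce the corollary.

\section{Isomorphisms between function fields}\label{sec:fields}

The two lemmas of this section compare an isomorphism of function fields with a given homeomorphism.

\begin{lemma}\label{lem:unique}
Let $\alpha$ be an automorphism of $X^\pf$ that fixes every point. Then $\alpha$ is the identity in characteristic zero, and a power of Frobenius in positive characteristic.
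\end{lemma}

\begin{proof}
In characteristic zero, every dense open subset of $X$ contains almost all points of a curve whose function field is a number field. Hence the closed points of prime norm are dense. For a local section $f$ of $\cO_X$, the function $\alpha^*f-f$ vanishes at all of them, so it is zero.

In positive characteristic, let $f\in K$ be transcendental over $\F_p$, and choose $a\geq0$ such that $g=(\alpha^*f)^{p^a}$ lies in $K$. At every closed point where both are regular, the values of $f$ and $g$ are conjugate over $\F_p$. The image of $(f,g)$ contains a dense open subset $W_0$ of an irreducible closed set $W\subset\mathbb{A}^2_{\F_p}$ of dimension $1$ or $2$. Every point of $W_0(\F_{p^n})$ lies on one of the curves
\[
T_2=T_1^{p^i},\qquad T_1=T_2^{p^i}\qquad(0\leq i\leq n/2).
\]
Suppose that $W$ is not a curve of this form, for any $i$. Then $\#W_0(\F_{p^n})$ is $O(np^n)$ if $\dim W=2$, and by B\'ezout's theorem it is $O(np^{n/2})$ if $\dim W=1$. Both bounds contradict the Lang--Weil estimate as $n$ runs through the multiples of a suitable integer. Thus $\alpha^*f=f^{p^{i(f)}}$ for some $i(f)\in\Z$.

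If $f_1$ and $f_2$ are algebraically independent, then applying this to $f_1f_2$ gives $i(f_1)=i(f_2)$. Any two transcendental elements are both independent of some third one, so $i(f)$ does not depend on $f$. The transcendental elements generate $K$, and the lemma follows.
\end{proof}

For a curve $Z\subset X$ we write $\cO_Z\subset K^\pf$ for the local ring of $X^\pf$ at the generic point of $Z$. It is a valuation ring.

\begin{lemma}\label{lem:local}
Let $\varphi\colon X\to Y$ be a homeomorphism and $\theta\colon K^\pf\to K'^{\,\pf}$ a field isomorphism. Suppose that, for each closed point $x\in X$, almost all curves $Z$ through $x$ satisfy $\theta(\cO_Z)=\cO_{\varphi(Z)}$. Then $\theta$ defines an isomorphism $X^\pf\to Y^\pf$ that induces $\varphi$.
\end{lemma}

\begin{proof}
Identify the two fields by $\theta$. Let $x$ be a closed point, and let $A$ and $A'$ be the local rings of $X^\pf$ at $x$ and of $Y^\pf$ at $\varphi(x)$. Let $\mathcal V$ and $\mathcal V'$ be the sets of valuations given by the curves through these two points. They are infinite and differ in only finitely many elements. By normality, $A$ is the intersection of the valuation rings of $\mathcal V$, and $A'$ of those of $\mathcal V'$.

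Suppose that some $a\in A$ is not in $A'$, and choose $\nu\in\mathcal V'$ with $\nu(a)<0$. Choose also $\nu_0\in\mathcal V\cap\mathcal V'$ and a non-zero $b\in A$ with $\nu_0(b)>0$. For large $n$ the element $z=a^nb$ satisfies $\nu(z)<0<\nu_0(z)$; in particular it lies in the maximal ideal of $A$. Define polynomials in $\Z[T]$ by
\[
g_1=1+T,\qquad g_{i+1}=1+Tg_1\cdots g_i.
\]
They are monic and pairwise comaximal, and each $g_i(z)$ is a unit of $A$.

The element $u=1/g_i(z)$ has $\nu(u)>0$ and $\nu_0(u-1)>0$. If it belonged to $A'$, then $u$ and $u-1$ would both lie in the maximal ideal. So $u\notin A'$, and there is a $\mu_i\in\mathcal V'$ with $\mu_i(g_i(z))>0$. Since $g_i$ is monic we have $\mu_i(z)\geq0$, and comaximality then shows that the $\mu_i$ are distinct. None of them lies in $\mathcal V$, which is a contradiction. Hence $A\subseteq A'$, and $A=A'$ by symmetry.

The ring of sections of $X^\pf$ or $Y^\pf$ over a non-empty open set is the intersection of the local rings at its closed points. Therefore $\varphi$ and $\theta$ identify the structure sheaves.
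\end{proof}

\section{Maps $\Theta_1$, $\Theta_2$, and $\Theta_3$}\label{sec:easy}

\subsection*{The maps $\Theta_1$ and $\Theta_3$}
Perfection does not change the residue fields of closed points. An isomorphism $X^\pf\to Y^\pf$ thus preserves norms, and with them the zeta functions of curves. Frobenius acts trivially on the topological space, so we obtain $\Theta_1$. The map $\Theta_3$ is an inclusion.

\subsection*{The map $\Theta_2$}
We isolate a closed point by choosing a curve on which its norm is the smallest.

\begin{lemma}
Every $\varphi\in\Iso_\zeta(X,Y)$ preserves norms.
\end{lemma}

\begin{proof}
Let $x\in X$ be a closed point. The closed points of norm less than $Nx$ form a finite set $S$. As $X$ is quasi-projective, $S\cup\{x\}$ lies in an affine open subset $\Spec R$. Choose a non-zero $f\in R$ that vanishes at $x$ and at no point of $S$. The closure of a component of its zero set through $x$ is a curve $Z$ that contains $x$ and avoids $S$.

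The least norm of a closed point on a curve is the least $m>1$ for which $m^{-s}$ occurs in the Dirichlet series of its zeta function. For $Z$ this is $Nx$, so it is $Nx$ for $\varphi(Z)$ too. Hence $N\varphi(x)\geq Nx$. The same argument for $\varphi^{-1}$ gives equality.
\end{proof}

\section{Fibred surfaces}\label{sec:fibred}

In this section we prove Theorem~\ref{thm:B}, and we assume its hypotheses throughout. The objects $B$, $k$, $C$ and $U$ belong to $X$, and $B'$, $k'$, $C'$ and $U'$ belong to $Y$.

Write $\varphi(X_v)=Y_{v'}$. The closed fibres cover the closed points, so $v\mapsto v'$ is a bijection, and the hypotheses hold for $\varphi^{-1}$ as well. The horizontal curves are also matched, by a bijection $P\mapsto P'$ from $U$ to $U'$. For a divisor $D$ supported on $U$ or on $X_v$, we denote by $D'$ its image under the additive extension of $\varphi$. Lemma~\ref{lem:curves}(1) gives $Nv=Nv'$, so $D\mapsto D'$ preserves degrees on the closed fibres.

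\begin{lemma}\label{lem:reduction}
We have $\deg P'=\deg P$ for all $P\in U$. If $D$ is an effective divisor on $C$ and $D_v$ is clean, then $(D')_{v'}=(D_v)'$.
\end{lemma}

\begin{proof}
Suppose that $D_v$ is clean. Then $D$ is clean, so $D'$ is defined. The divisor $(D_v)'$ is reduced of degree $\deg D$, and by (R1) its support lies in that of $(D')_{v'}$. Hence $(D_v)'\leq(D')_{v'}$, and $\deg D\leq\deg D'$. By (R2) this applies to $D=P$ for some $v$, and by symmetry $\deg P=\deg P'$. The two sides of the inequality of divisors therefore have the same degree, so they are equal.
\end{proof}

\subsection*{Pencils}

\begin{definition}
A function $h\in k(C)$ is \emph{admissible} if it is non-constant and its fibres over $0$, $1$ and $\infty$ are clean. Admissible functions on $C'$ are defined in the same way.
\end{definition}

Fix an admissible function $h$, with fibres $D_t$. Let $B_0\subset B$ be a dense open subset at whose closed points (R3) holds and $(D_\infty)_v$ is clean. Let $\cO$ be the ring of elements of $k$ that are integral at all $v\in B_0$, and put
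\[
\cT=\{t\in\cO : D_t\text{ is clean}\}.
\]
This set contains $0$ and $1$. Given $t_0\in\cT$, it follows from (R2), (R3) and Lemma~\ref{lem:reduction} that, for almost all $v\in B_0$,
\begin{equation}\label{eq:congruence}
t\in\cO,\ \ t\equiv t_0 \bmod v\quad\Longrightarrow\quad t\in\cT\ \text{ and }\ (D_t')_{v'}=(D_{t_0}')_{v'}.
\end{equation}

\begin{lemma}\label{lem:constant}
Let $E$ be a finite extension of $k'$. Suppose that either $A$ is an abelian variety over $E$ and $\Lambda=A(E)$, or $A=\Gm$ and $\Lambda$ is the group of elements of $E$ that are units above $v'$ for all $v\in B_0$. Let $\delta\colon\cT\to\Lambda$ be a map such that, for almost all $v$, the reduction of $\delta(t)$ at each place above $v'$ depends only on $(D_t')_{v'}$. Then $\delta$ is constant.
\end{lemma}

\begin{proof}
We write $A$ additively. Let $t_0,t_1\in\cT$. We first show that $\delta(t_1)-\delta(t_0)$ has finite order.

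Fix a prime $\ell\neq p$ and an integer $n\geq1$, and put $E_n=E(A[\ell^n])$. Let $M$ be the field generated over $E$ by all points $c$ of $A$ with $\ell^nc\in\Lambda$. Since $\Lambda\otimes\Z[1/p]$ is finitely generated, $\Lambda/\ell^n\Lambda$ is finite, and $M/E$ is a finite Galois extension.

For every $\sigma\in\Gal(M/E_n)$ and $i\in\{0,1\}$, the Chebotarev density theorem provides a place $w_{\sigma,i}$ of $M$, unramified over $E$, with Frobenius element $\sigma$. Each can be chosen in infinitely many ways. So we may assume that $w_{\sigma,i}$ lies above $v_{\sigma,i}'$ for pairwise distinct points $v_{\sigma,i}\in B_0$, that it does not divide $\ell$, and that $A$ has good reduction there. We may also assume that the hypothesis on $\delta$ holds at $v_{\sigma,i}$, and that \eqref{eq:congruence} holds there for $t_i$.

By the Chinese remainder theorem there is a $t\in\cO$ with
\[
t\equiv t_i \bmod v_{\sigma,i}\qquad\text{for all $\sigma$ and $i$.}
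\]
Then $t\in\cT$, and $b_i=\delta(t)-\delta(t_i)$ reduces to zero at every $w_{\sigma,i}$. Choose $c_i\in A(M)$ with $\ell^nc_i=b_i$. The reduction of $c_i$ at $w_{\sigma,i}$ is killed by $\ell^n$. It is therefore the reduction of a point of $A[\ell^n]$, and such points are fixed by $\sigma$. So the point $\sigma c_i-c_i$ of $A[\ell^n]$ reduces to zero, and hence is zero. As this holds for all $\sigma$, we get $c_i\in A(E_n)$. Thus
\[
\delta(t_1)-\delta(t_0)=b_0-b_1\in\ell^nA(E_n).
\]
Since $n$ was arbitrary, Lemma~\ref{lem:serre} shows that any two values of $\delta$ differ by a point of finite order.

The group $\Lambda$ has only finitely many elements of prime order: its torsion of order prime to $p$ is finite, and so is its $p$-torsion. At almost all places none of these elements reduces to zero, and then reduction is injective on the torsion of $\Lambda$. Take two such places, lying above $v_0'\neq v_1'$, such that the hypothesis on $\delta$ and \eqref{eq:congruence} for $t_i$ hold at $v_i$. If $t\equiv t_i\bmod v_i$ for $i=0,1$, then $\delta(t_0)=\delta(t)=\delta(t_1)$.
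\end{proof}

\begin{lemma}\label{lem:pencil}
There is a unique function $h'\in k'(C')$ whose fibres over $0$, $1$ and $\infty$ are $D_0'$, $D_1'$ and $D_\infty'$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reduction}, the divisors $D_t'$ for $t\in\cT\cup\{\infty\}$ have the same degree. They are reduced and pairwise disjoint. Apply Lemma~\ref{lem:constant} to the Jacobian of $C'$, with $\delta(t)$ the class of $D_t'-D_0'$. We find that this class is zero. So for each $t\in\cT$ there is a $g_t\in k'(C')$ with
\[
\dv g_t=D_t'-D_0'.
\]

Next let $y_1$ and $y_2$ be geometric points of $D_\infty'$, defined over a finite extension $E$ of $k'$, and put
\[
\delta(t)=g_t(y_1)/g_t(y_2)\in E^\times.
\]
This does not depend on the choice of $g_t$. We check that Lemma~\ref{lem:constant} applies to it.

Let $v\in B_0$ and $t\in\cT$. By Lemma~\ref{lem:reduction}, the divisor $(D_\infty')_{v'}$ equals $((D_\infty)_v)'$, and in particular it is supported on $Y$. If one of its points $\varphi(x)$ were in the support of $(D_t')_{v'}$, then by (R1) the point $x$ would lie in both $(D_\infty)_v$ and $(D_t)_v$. But these are different fibres of $h_v$, because $t$ is integral at $v$. Thus, at any place above $v'$, the reductions of $y_1$ and $y_2$ lie outside $(D_t')_{v'}$ and $(D_0')_{v'}$. By (R4), $\delta(t)$ is a unit at that place, with residue $\bar g_t(\bar y_1)/\bar g_t(\bar y_2)$. The function $\bar g_t$ is determined up to a scalar by its divisor, so this residue depends only on $(D_t')_{v'}$.

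We conclude that $\delta(1)=\delta(0)=1$. Hence $g_1$ takes one value $c$ at all geometric points of $D_\infty'$, and $c\in k'^{\times}$ by Galois invariance. Since $\deg g_1=\deg D_\infty'$, the divisor $D_\infty'$ is the whole fibre of $g_1$ over $c$. The function $h'=c/(c-g_1)$ has the required fibres. It is unique, as a function is determined by its divisor and one non-zero value.
\end{proof}

The construction is symmetric in $X$ and $Y$, so $h\mapsto h'$ is a bijection between the admissible functions on $C$ and those on $C'$. It satisfies
\begin{equation}\label{eq:rules}
\dv h'=(\dv h)',\qquad (1-h)'=1-h'.
\end{equation}
Moreover, for $Q\in U$ and $a\in\{0,1,\infty\}$, we have $h(Q)=a$ if and only if $h'(Q')=a$.

\subsection*{The isomorphism of fields}
Call $f\in k(C)^\times$ \emph{simple} if its divisors of zeros and of poles are clean. Non-zero constants and admissible functions are simple. The next lemma supplies admissible functions with prescribed values.

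\begin{lemma}\label{lem:approx}
Let $f_1,\dots,f_r$ be simple, let $Q_1,\dots,Q_s\in U$ be distinct, and let $a_j\in k(Q_j)^\times$. There is an $e\in k(C)$ with $e(Q_j)=a_j$ for all $j$, such that $e,ef_1,\dots,ef_r$ are admissible.
\end{lemma}

\begin{proof}
We may assume that $f_1=1$. Let $\Sigma$ be the finite set of geometric points of $C$ that lie outside $U$, or on some $Q_j$, or on some $\dv f_i$. Choose a reduced effective divisor $H$ of large degree that avoids $\Sigma$. By Riemann--Roch, the sections $e\in H^0(C,\cO_C(H))$ with $e(Q_j)=a_j$ for all $j$ form a non-empty affine space over $k$. Over an algebraic closure of $k$, a member of this space can have any derivative at a given point of some $Q_j$, and any first-order jet at a given point not on the $Q_j$.

Each of the following conditions therefore holds only on a proper closed subset of this space.
\begin{itemize}
\item The function $e$ has no pole at some point of $H$, or it vanishes at some point of $\Sigma$.
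\item Some $ef_i$ takes the value $1$ at a point outside $U$.
\item Some $ef_i-1$ has a multiple zero at a point of some $Q_j$.
\item The function $e$, or some $ef_i-1$, has a multiple zero outside $\Sigma$ and $H$.
\end{itemize}
For the last condition, note that a multiple zero at a given point is a condition of codimension two, and that the point moves on a curve. As $k$ is infinite, some $e$ defined over $k$ satisfies none of the conditions. It has the required properties.
\end{proof}

\begin{lemma}\label{lem:residue}
For every $Q\in U$ there is a field isomorphism $\sigma_Q\colon k(Q)\to k'(Q')$ such that $\sigma_Q(h(Q))=h'(Q')$ for all admissible $h$ without a pole at $Q$.
\end{lemma}

\begin{proof}
Suppose that $f$, $g$ and $fg$ are admissible, and that $f(P)=g(P)=1$ for some $P\in U$. Then
\begin{equation}\label{eq:product}
(fg)'=f'g',
\end{equation}
because both sides have the same divisor by \eqref{eq:rules} and take the value $1$ at $P'$.

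Let $f_1$ and $f_2$ be admissible with $f_1(Q)=f_2(Q)=a\in k(Q)$. We claim that $f_1'(Q')=f_2'(Q')$. This is known if $a$ is $0$ or $1$. Otherwise choose points $P_i$ with $f_i(P_i)=1$; they lie in $U$ and differ from $Q$. By Lemma~\ref{lem:approx} there is an $e$ with $e(Q)=a$ and $e(P_1)=e(P_2)=1$ such that $e$, $e/f_1$ and $e/f_2$ are admissible. Now \eqref{eq:product} gives $e'=(e/f_i)'f_i'$, and $(e/f_i)'(Q')=1$. So both $f_i'(Q')$ equal $e'(Q')$.

By Lemma~\ref{lem:approx}, every element of $k(Q)^\times$ is the value at $Q$ of an admissible function. The formula in the statement, together with $\sigma_Q(0)=0$, thus defines a map $\sigma_Q$. By symmetry it is a bijection.

Given $a,b\in k(Q)^\times$, choose a point $P\neq Q$ in $U$. Two applications of Lemma~\ref{lem:approx} give $f$ and $g$ with $f(Q)=a$, $g(Q)=b$ and $f(P)=g(P)=1$, such that $f$, $g$ and $fg$ are admissible. By \eqref{eq:product} we have $\sigma_Q(ab)=\sigma_Q(a)\sigma_Q(b)$. By \eqref{eq:rules} we have $\sigma_Q(1-a)=1-\sigma_Q(a)$. Hence, for $a\neq0$ and any $b$,
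\[
\sigma_Q(a-b)=\sigma_Q(a)\,\sigma_Q(1-b/a)=\sigma_Q(a)-\sigma_Q(b).
\]
The same identity holds for $a=0$, since an isomorphism between the multiplicative groups of two fields sends $-1$ to $-1$. So $\sigma_Q$ is a field isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $h_1,\dots,h_r$ be admissible and let $\Psi\in\Z[T_1,\dots,T_r]$. For almost all $Q\in U$, the map $\sigma_Q$ sends the value of $\Psi(h_1,\dots,h_r)$ at $Q$ to the value of $\Psi(h_1',\dots,h_r')$ at $Q'$. So one of these two functions is zero if and only if the other is.

By Lemma~\ref{lem:approx}, every simple function is a quotient of admissible ones. The simple functions generate the field $k(C)$, as they include the non-zero constants and the quotients of general linear forms in a projective embedding. The same holds on $C'$. Therefore $h\mapsto h'$ extends to a field isomorphism
\[
\theta\colon k(C)\to k'(C').
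\]

For $c\in k^\times$, choose $e$ such that $e$ and $ce$ are admissible. Then $\theta(c)=(ce)'/e'$ has trivial divisor. Hence $\theta(k)\subseteq k'$, and equality holds by symmetry. So $\theta$ induces a bijection between the closed points of $C$ and of $C'$. For admissible $h$, this bijection maps $h^{-1}(1)$ onto $h'^{-1}(1)$, and so does $P\mapsto P'$.

Given $Q\in U$, choose an admissible $h_1$ with $h_1(Q)=1$. Then choose an admissible $h_2$ that takes the value $1$ at $Q$ and at no other point of $h_1^{-1}(1)$. Intersecting the two fibres, we see that $\theta$ maps the place $Q$ to the place $Q'$.

The extension of $\theta$ to the perfect closures therefore satisfies $\theta(\cO_Z)=\cO_{\varphi(Z)}$ for every horizontal curve $Z$ on $X$. Only one curve through a closed point is not horizontal, so Lemma~\ref{lem:local} completes the proof.
\end{proof}

\section{The map $\Theta_4$}\label{sec:theta4}

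Let $\varphi\in\Iso_N^\circ(X,Y)$. By \emph{shrinking} we mean replacing $X$ by a dense open subset, and $Y$ by its image under $\varphi$.

\subsection*{Compatible fibrations}

\begin{lemma}\label{lem:fibrations}
After shrinking and inseparable modifications, $X$ and $Y$ can be fibred in such a way that $\varphi$ satisfies the hypotheses of Theorem~\ref{thm:B}.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ preserves all norms. A surface of characteristic zero has closed points of infinitely many residue characteristics, so $K$ and $K'$ have the same characteristic.

If it is zero, apply Lemma~\ref{lem:standard} to the algebraic closures of $\Q$ in $K$ and in $K'$, and shrink. The closed fibres are exactly the curves whose closed points all have the same residue characteristic. So $\varphi$ preserves them.

For the rest of the proof the characteristic is $p>1$. Apply Lemma~\ref{lem:standard} to the algebraic closure in $K$ of $\F_p(x)$, for any transcendental $x\in K$. We may then assume that $X$ is fibred over some $B$.

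\emph{Step 1: coordinates on $Y$.} The divisor class group of a normal integral scheme of finite type over $\Z$ is finitely generated; see \cite{Kahn}. So $Y$ has a dense affine open subset whose coordinate ring is factorial. Let $y_1,\dots,y_d$ be non-zero generators of this ring over $\F_p$. Invert the $y_i$, and invert $u-1$ for each $u\neq1$ among the $y_i$ and the products $y_iy_j$. Call the resulting factorial ring $R$, and shrink so that $Y=\Spec R$.

\emph{Step 2: a bound for the degrees.} The fibres of $\Xb\to B$ have constant genus, and $\Xb\setminus X$ is finite over $B$. By Lemma~\ref{lem:curves}(2) there is thus a positive integer $c$ such that
\[
\deg\zeta_{X_v}\leq cn\qquad\text{whenever }Nv=p^n.
\]
Put $Z_v=\varphi(X_v)$. Let $L_v$ be its function field, $g_v$ its genus, and $r_v$ its number of points at infinity. By Lemma~\ref{lem:curves}(1), the constant field of $L_v$ has order $Nv$. Since $\zeta_{Z_v}=\zeta_{X_v}$, part (2) of that lemma gives
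\[
2g_v-2+r_v\leq c.
\]

The restrictions of $y_1,\dots,y_d$ generate the imperfect field $L_v$. So one of them, say $y_i$, is not a $p$-th power in $L_v$. For every $j$, at least one of $y_j$ and $y_iy_j$ is then not a $p$-th power. By Lemma~\ref{lem:curves}(3), this function and $y_i$ have degree at most $c$ on $Z_v$. Hence every $y_j$ has degree at most $2c$ on $Z_v$. The degree is subadditive for sums and products, and unchanged by inversion. Consequently each element of $R$ has a degree on $Z_v$ that is bounded independently of $v$.

\emph{Step 3: a fibration of $Y$.} Put $m=c+3$. Choose distinct closed points $w_1,\dots,w_m$ of $B$, and let $f_i\in R$ generate the prime ideal of $Z_{w_i}$. For any other $v$, the curve $Z_v$ is disjoint from the $Z_{w_i}$, so the $f_i$ are units on it. Their orders at the places of $L_v$ at infinity form an integer matrix with $m$ rows and at most $r_v\leq c+2$ columns. By Step~2 its entries are bounded independently of $v$.

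Infinitely many $v$ therefore give the same matrix, and its rows satisfy a relation with coefficients $(a_1,\dots,a_m)\in\Z^m\setminus\{0\}$. The function
\[
f=f_1^{a_1}\cdots f_m^{a_m}
\]
is constant on $Z_v$ for all these $v$. It is transcendental over $\F_p$, because its divisor on $Y$ is not zero.

Apply Lemma~\ref{lem:standard} to the algebraic closure of $\F_p(f)$ in $K'$. After an inseparable modification and shrinking, $Y$ is fibred over a curve $B'$, and $f$ comes from a non-constant function on $B'$. A curve on which $f$ is constant does not dominate $B'$, so it is a closed fibre. Thus infinitely many $Z_v$ are closed fibres of $Y$. Any other $Z_v$ is disjoint from these, so its image in $B'$ omits infinitely many points. It does not dominate $B'$ either, and so it too is a closed fibre.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:fibrations} and Theorem~\ref{thm:B}, the restriction of $\varphi$ to a dense open subset is induced by an isomorphism of perfections. The resulting isomorphism $\theta\colon K^\pf\to K'^{\,\pf}$ satisfies $\theta(\cO_Z)=\cO_{\varphi(Z)}$ for almost all curves $Z$ on the original surface $X$. By Lemma~\ref{lem:local}, $\varphi$ is induced by an isomorphism $X^\pf\to Y^\pf$, and we let $\Theta_4(\varphi)$ be its class.

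An element of any of the four sets is determined by its homeomorphism; for $\Iso(X,Y)$ this is Lemma~\ref{lem:unique}. Going once around the diagram, from any corner, is therefore the identity, and all four maps are bijections.
\end{proof}

\subsection*{Linear equivalence}

\begin{proof}[Proof of the corollary]
We first show that $\varphi$ preserves norms. Let $x\in X$ be a closed point, and let $D$ be an effective ample divisor that avoids $x$. For every $n$, the map $\varphi$ is a bijection between the finite sets $|nD|$ and $|n\varphi(D)|$. It matches the members through $x$ with the members through $\varphi(x)$.

The member $\dv f+nD$ passes through $x$ if and only if $f(x)=0$. The union of the spaces $H^0(X,\cO_X(nD))$ is the ring of functions on the affine scheme $X\setminus D$, and this ring maps onto the residue field at $x$. So the proportion of members through $x$ tends to $1/Nx$ as $n\to\infty$. On $Y$, the same limit is the reciprocal of the order of the image of $\cO_Y(Y\setminus\varphi(D))$ in the residue field at $\varphi(x)$. Hence $Nx\leq N\varphi(x)$, and equality follows by symmetry.

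By Theorem~\ref{thm:main}, $\varphi$ is induced by an isomorphism of perfections, with associated field isomorphism $\theta\colon K^\pf\to K'^{\,\pf}$. For a curve $Z$ define $e_Z>0$ by
\[
\ord_{\varphi(Z)}\theta(f)=e_Z\ord_Zf\qquad(f\in K^\times).
\]
For some $a$ we have $\theta(K^{p^a})\subseteq K'$ and $\theta^{-1}(K'^{\,p^a})\subseteq K$. So $p^ae_Z$ and $p^a/e_Z$ are integers, and the $e_Z$ range over finitely many powers of $p$. We claim that they are all equal.

The operator $Z\mapsto e_ZZ$ preserves the $\Q$-span $\mathcal P$ of the principal divisors on $X$, since it sends $\dv f$ to $\varphi^{-1}(\dv\theta(f))$. The projections onto its eigenspaces are polynomials in it, and so they preserve $\mathcal P$ too. In other words, for every eigenvalue $\lambda$, the part of a principal divisor that is supported on the curves with $e_Z=\lambda$ lies in $\mathcal P$.

Let $K_\lambda$ be the ring of $f\in K$ whose poles all have $e_Z=\lambda$. As $X$ is proper, $\mathcal P$ contains no non-zero effective divisor. So the zeros of a non-zero $f\in K_\lambda$ also have $e_Z=\lambda$, and $K_\lambda$ is a field. Together with the previous paragraph, this shows that $\ord_Z$ is non-trivial on $K_\lambda$ exactly when $e_Z=\lambda$.

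If $K$ is algebraic over some $K_\lambda$, the claim follows. Otherwise every $K_\lambda$ has transcendence degree one. A transcendental element $f_\lambda\in K_\lambda$ is then constant or infinite on every curve with $e_Z=\lambda$. Take a closed point at which all $f_\lambda$ are regular. Every curve through it lies in the fibre through that point of one of the finitely many $f_\lambda$. There would be only finitely many such curves, which is impossible. This proves the claim.

After composing $\theta$ with a power of Frobenius, we have $e_Z=1$ for all $Z$. For $f\in K^\times$ there is by hypothesis a function in $K'$ with divisor $\varphi(\dv f)=\dv\theta(f)$. It differs from $\theta(f)$ by a factor in the finite constant field of $Y$. Hence $\theta(K)\subseteq K'$, and $\theta(K)=K'$ by symmetry. By normality, the local rings of $X$ are the intersections of $K$ with those of $X^\pf$, and likewise for $Y$. So $\theta$ gives an isomorphism $X\to Y$ that induces $\varphi$. It is unique by Lemma~\ref{lem:unique}, as no non-trivial power of Frobenius maps $K$ onto itself.
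\end{proof}

\begin{remark}
The perfections cannot be omitted from Theorem~\ref{thm:A}. The map $(x,y)\mapsto(x,y^p)$ is a norm-preserving homeomorphism of $\mathbb{A}^2_{\F_p}$. It has degree $p$, whereas Frobenius has degree $p^2$, so by Lemma~\ref{lem:unique} it is not induced by an automorphism of $\mathbb{A}^2_{\F_p}$. Nor can normality simply be dropped, since $\Spec\Z[x]\to\Spec\Z[x^2,x^3]$ is a norm-preserving homeomorphism. Finally, the statement is false in dimension one: interchanging the two primes of $\Z[i]$ above $5$ and fixing all other points gives a norm-preserving homeomorphism that comes from no automorphism.
\end{remark}

\end{document}
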